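\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\newcommand{\ff}{\mathbf f}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

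\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Power Series Expansions at Non-Split Primes\\
and Interpolation in All Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a newform of even weight and trivial character, $K$ an imaginary quadratic field and $p$ any prime that does not split in $K$. We show that at most two bounded $p$-adic measures interpolate the square roots of all the central values in a $p$-adic family of anticyclotomic twists of $f$ over $K$. There is no Heegner hypothesis, the local component of $f$ at $p$ is arbitrary, and $p$ may be $2$ or divide the discriminant of the Shimura curve. The same measures serve for every infinity type, although the values come from a Shimura curve for large types and from a definite quaternion algebra for small ones. The proof uses expansions of modular forms on the Lubin-Tate and Drinfeld towers.

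\medskip\noindent
2020 Mathematics Subject Classification 11F67, 11F85, 11G18
\end{abstract}

\section*{Introduction}
Let $\pi$ be the automorphic representation generated by a newform of weight $2\ka$ and trivial character, and let $K$ be an imaginary quadratic field. An anticyclotomic character $\chi$ of $K$ has weight $n$ if $\chi_\infty(z)=(z/\bar z)^n$. By expanding modular forms around CM points, Mori \cite{Mori} obtained a $p$-adic measure whose moments are square roots of the values $L(\pi_K\otimes\chi,\frac12)$ along a sequence of characters of weights $n\geq\ka$. His theorem assumes a Heegner hypothesis, and that $p$ is odd, prime to the level and split in $K$. For split primes it has since been extended very far \cite{BDP,Brooks,Hsieh,LZZ}.

Less is known when $p$ does not split. Andreatta and Iovita \cite{AI} construct locally analytic functions, for $p$ odd and prime to the level and for characters of large conductor at $p$; see also Kriz \cite{Kriz}. Fan and Wan \cite{FW} extend their construction to all $p$, provided that $\pi_p$ is a principal series and the quaternion algebra is split at $p$. These functions interpolate values with $n\geq\ka$. The values with $|n|<\ka$ are periods on a definite quaternion algebra. They have been interpolated separately, for forms of finite slope \cite{BD,CH,DI}. A first link between the two ranges is due to Franc \cite{Franc}, in the case where $\pi_p$ is special and $p$ divides the discriminant. For CM elliptic curves, Rubin \cite{Rubin} and Burungale, Kobayashi, Nakamura and Ota \cite{BKNO} obtain bounded measures at non-split primes as coordinates of a global element in a free local module. We borrow that point of view.

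The purpose of this paper is to treat every non-split prime with no further hypothesis. Fix a $p$-adic family $\cX$ of anticyclotomic characters, with base point $\chi_0$. It falls into three ranges: $n\geq\ka$, $|n|<\ka$ and $n\leq-\ka$. Theorem \ref{th:main} gives $d\leq2$ bounded measures $\mu_i$ on an anticyclotomic class group $\cG$ such that
\begin{equation}\label{eq:main}
\Omega_p^{-2n}\Bigl(\sum_{i=1}^dA_i(\wh\chi_p)\int_\cG\wh\chi\wh\chi_0^{-1}\,d\mu_i\Bigr)^2
=c\,\chi(\sigma)\,C_\ka(n)\,\Omega_\infty^{-2n}\,L^{(p)}(\pi_K\otimes\chi,\tfrac12)
\end{equation}
for \emph{every} $\chi\in\cX$, whatever its weight and its conductor at $p$. Here $C_\ka(n)$ is $(|n|-\ka)!\,(|n|+\ka-1)!$ in the two outer ranges and $1$ in the middle one. The periods, the constant $c\neq0$ and the idele $\sigma$ are fixed within each range. The multipliers $A_i$ see only the component at $p$ of the avatar $\wh\chi$. They are shared by all fields and families with the same completion $K_p$ and the same quaternion algebra. One consequence is that non-vanishing passes from one range to another (corollary \ref{cor:nonvan}).

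The family determines an indefinite algebra $D$ and a definite algebra $D'$, which differ only at $p$ and $\infty$. The main step, theorem \ref{th:free}, places the forms on both algebras in a single free module over the Iwasawa algebra of $K_p^\times/\Q_p^\times$. If $D$ is split at $p$, this module consists of bounded sections on the Lubin-Tate tower. The Kirillov model allows us to study it on the boundary of the supersingular disc, and de Rham cohomology leads from $D$ to $D'$. If $D$ is ramified at $p$ we go in the opposite direction. The module comes from $D'$, its rank is given by the $p$-adic Langlands correspondence, and we map it to the Drinfeld tower.

We do not give the $A_i$ in closed form: in the outer ranges they are Taylor coefficients of $d$ fixed sections on the tower. Nor do we make $c$ explicit.

\paragraph{Notations and Conventions.}
We fix embeddings of $\Qb\supset K$ in $\C$ and $\C_p$. The prime $p$ is inert or ramified in $K$. The coefficient field $F$ is a finite extension of $\Q_p$ containing the quadratic ones, and we enlarge it when needed. Its ring of integers, uniformizer and residue field are $\cO$, $\varpi$ and $k$. Measures are $F$-valued and bounded. For a group $H$ over $\Q$ we put $H_v=H(\Q_v)$ and $[H]=H(\Q)\backslash H(\A_f)$. In $\PGL_2(\Q_p)$ we let $U_0=\PGL_2(\Z_p)$ and $\sa=\mathrm{diag}(p^{-1},1)$, and $P\supset N$ are the upper triangular and unipotent subgroups. The function $L^{(p)}$ has no factors at $p$ and $\infty$. We write $\rho_p$ for the restriction to $\mathrm{Gal}(\Qb_p/\Q_p)$ of the Galois representation of $\pi$, normalized to have cyclotomic determinant.

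Let $T$ be the torus $K^\times/\Q^\times$ and $\lambda(t)=t/\bar t$. Write $T_p=\Delta\times\Gamma$ with $\Delta$ finite and $\Gamma\simeq\Z_p$ generated by $\gamma$. The ring $\Lambda=\cO[[T_p]][1/p]$ is a product of principal ideal domains, indexed by the characters $\eta$ of $\Delta$. Let $T_i\subset T_p$ be the image of $(\Z_p+p^i\cO_{K_p})^\times$. For large $i$ it lies in $\Gamma$, and $\gamma_i$ denotes a generator. If $K_p\subset\mathrm M_2(\Q_p)$, the orbits of $T_p$ on the vertices of the Bruhat-Tits tree are sets $S_i\simeq T_p/T_i$, $i\geq0$. For $i\geq1$ a vertex of $S_i$ has one neighbour in $S_{i-1}$, and $p$ neighbours in $S_{i+1}$ which $T_i$ permutes transitively.

\section{Shimura curves and toric periods}

\subsection{Quaternion algebras.}\label{se:quat}
An anticyclotomic character is a character $\chi$ of $T(\Q)\backslash T(\A)$. If $\chi_\infty=\lambda^n$, its avatar is the character $\wh\chi(t)=\chi(t)\lambda(t_p)^n$ of $[T]$. Let $T^c$ be the maximal compact subgroup of $T(\A_f^p)$ and let $\cG=[T]/T^c$. The map $T_p\to\cG$ has finite kernel and cokernel. The \emph{family} $\cX$ of $\chi_0$ is the set of anticyclotomic characters that agree with $\chi_0$ on $T^c$.

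We recall the theorem of Tunnell and Saito \cite{Tunnell,HSaito}. At each place $v$ there is exactly one quaternion algebra containing $K_v$ for which the Jacquet-Langlands transfer of $\pi_v$ has $\chi_v^{-1}$ as a $T_v$-quotient. The multiplicity is one. The root number of $L(\pi_K\otimes\chi,s)$ is $+1$ exactly when an even number of these algebras are ramified. A transfer that does not exist is taken to be $0$.

At a prime $\ell\neq p$ this algebra depends only on $\cX$. Let $D$ be the indefinite and $D'$ the definite algebra over $\Q$ with these completions. Exactly one of them is split at $p$. Put $G=D^\times/\Q^\times$, $G'=D'^\times/\Q^\times$ and $J=G'_p$. The transfers of $\pi$ are
$$
\pi^D=\pi_\infty\otimes\pi_p^D\otimes\pi^p,\qquad
\pi^{D'}=V\otimes\pi_p^{D'}\otimes\pi^p,
$$
where $V$ is the irreducible algebraic representation of dimension $2\ka-1$. Thus $\chi\in\cX$ has root number $+1$ if and only if $\chi_p^{-1}$ occurs in $\pi_p^D$ when $|n|\geq\ka$, and in $\pi_p^{D'}$ when $|n|<\ka$. We put
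$$
d=\begin{cases}1&\text{if $D$ is ramified at $p$ and $\rho_p$ is reducible over $\Qb_p$,}\\
2&\text{otherwise.}\end{cases}
$$
We embed $K$ in $D$ and $D'$ and identify $G(\A_f^p)=G'(\A_f^p)$ compatibly; the choice is made precise in \S\ref{se:towers}. Let $\ep\in G(\Q)$ and $\ep'\in G'(\Q)$ be involutions that induce conjugation on $K$.

\subsection{Expansions at CM points.}
Let $X_U$ be the complete Shimura curve of $D$ of a small level $U$, and $\Omega^m$ the $m$-th power of its sheaf of differentials, with logarithmic poles at the cusps if there are any. We realize $\pi_p^D\otimes\pi^p$ in the sections of $\Omega^\ka$. This gives it a model over a number field. On $\pi^{D'}$ we use the rational structure given by the values on $G'(\A_f)$.

Let $\tau$ be a fixed point of $T_\infty$ in $\C-\R$ and let $w_\infty$ be a multiple of $(z-\tau)/(z-\bar\tau)$. We choose them so that
$$
w_\infty(t^{-1}z)=\lambda(t)w_\infty(z),\qquad w_\infty(\ep z)=1/w_\infty(z).
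$$
Let $x=[\tau,1]$. The de Rham cohomology of the universal elliptic curve, or of the universal abelian surface cut by an idempotent, is a bundle $\mathsf H$ of rank two. The Gauss-Manin connection and the Hodge line identify the formal neighbourhood of $x$ with that of a point of $\PP(\mathsf H_x)$. Choose a coordinate $w$ on this line, defined over $\Qb$, with zero at $x$ and pole at the other eigenline of $K$. Over $\C$ we have $w=\Omega_Kw_\infty$ for a constant $\Omega_K$. For $f\in\pi_p^D\otimes\pi^p$ write
$$
f=\sum_{r\geq0}\frac{b_r(f)}{r!}\,w^r\,dw^\ka .
$$
The $b_r(f)$ are algebraic if $f$ is. They are the normalized Maass derivatives of $f$ at $x$.

\subsection{Special $L$-values.}
Each local representation carries an invariant bilinear form $(\,,\,)$. If $e\neq0$ is an eigenvector for a non-split $T_v$, then $(e,\ep e)\neq0$ by multiplicity one. We call $e$ \emph{normalized} if $(e,\ep e)=1$, with $\ep'$ in place of $\ep$ for $G'$.

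Let $\chi\in\cX$ have root number $+1$. Let $v_\chi$ be a normalized vector of character $\chi_p^{-1}$, in $\pi_p^D$ or $\pi_p^{D'}$ according to the range. For $|n|<\ka$ let $e_n\in V$ be a normalized vector of character $\lambda^{-n}$. Given $f^p\in\pi^p$, put $f=v_\chi\otimes f^p$ and
$$
I(\chi)=\int_{[T]}I_t\,\chi(t)\,dt,\qquad
I_t=\begin{cases}
b_{n-\ka}(tf)&\text{if }n\geq\ka,\\
(e_n\otimes f)(t)&\text{if }|n|<\ka,\\
b_{-n-\ka}(\ep tf)&\text{if }n\leq-\ka.
\end{cases}
$$
The measure has total mass one, and the integral is a finite sum. Put $\Omega_\infty=\Omega_K$, $1$, $\Omega_K^{-1}$ in the three ranges respectively.

\begin{pro}\label{pr:wald}
There is an algebraic vector $f^p\neq0$, on which $T^c$ acts by $\chi_0^{-1}$, and for each range there are $c\in\C^\times$ and $\sigma\in T(\A_f)$, such that
$$
I(\chi)^2=c\,\chi(\sigma)\,C_\ka(n)\,\Omega_\infty^{-2n}\,L^{(p)}(\pi_K\otimes\chi,\tfrac12)
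$$
for all $\chi\in\cX$ of root number $+1$ in that range.
\end{pro}

\begin{proof}
Let $\ff=\otimes\ff_v\in\pi^D$. The period of $\ep\ff$ against $\chi^{-1}$ equals that of $\ff$ against $\chi$. Hence Waldspurger's formula \cite{Wald}, \cite[theorem 1.4]{YZZ} reads
$$
\Bigl(\int_{T(\Q)\backslash T(\A)}\ff\chi\Bigr)^2
=c_S\,L^S(\pi_K\otimes\chi,\tfrac12)\prod_{v\in S}\int_{T_v}(t\ff_v,\ep\ff_v)\chi_v(t)\,dt .
$$
Here $S\ni p,\infty$ is a finite set outside which all data are unramified, and $c_S\neq0$ does not depend on $\chi\in\cX$. The same holds for $\pi^{D'}$ and $\ep'$.

At a non-split prime $\ell\neq p$ in $S$ we take an eigenvector of character $\chi_{0,\ell}^{-1}$. The local integral and the Euler factor are then non-zero constants. At a split $\ell\in S$ we identify $T_\ell$ with the diagonal torus and use the Kirillov model. Up to a constant the local integral is $Z(\ff_\ell,\chi_\ell)Z(\ep\ff_\ell,\chi_\ell^{-1})$, where $Z$ is the Mellin transform. Take for $\ff_\ell$ the vector corresponding to the new vector of $\pi_\ell\otimes\chi_{0,\ell}$. Since $\chi_\ell/\chi_{0,\ell}$ is unramified, $Z(\ff_\ell,\chi_\ell)$ is a fixed multiple of $L(\pi_\ell\otimes\chi_\ell,\frac12)$. By the local functional equation, the integral is the Euler factor of $\pi_K\otimes\chi$ times a non-zero constant times the value of $\chi_\ell$ at a fixed element. This defines $f^p$. The normalized vectors $v_\chi$ and $e_n$ contribute constants, which settles the middle range.

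Let $e\in\pi_\infty$ be the vector for which $(e\otimes f)(g_\infty,g)$ is the value of $g_\infty^*(gf)/dw_\infty^\ka$ at $x$. Let $R$ be the element of the complexified Lie algebra that acts as $d/dw_\infty$. Its conjugate $R'$ by $\ep$ acts as $-w_\infty^2d/dw_\infty$. Then
$$
(R^re\otimes f)(t)=\Omega_K^{\ka+r}b_r(tf),\qquad
(\ep R^re\otimes f)(t)=\Omega_K^{\ka+r}b_r(\ep tf)
$$
for $t\in T(\A_f)$. From $R'R^re=-r(r+2\ka-1)R^{r-1}e$ we get
$$
(R^re,\ep R^re)=\frac{r!\,(r+2\ka-1)!}{(2\ka-1)!}\,(e,\ep e).
$$
Taking $r=|n|-\ka$ gives the outer ranges.
\end{proof}

\section{Uniformization}

\subsection{The two towers.}\label{se:towers}
Let $\cM=(\cM_U)_{U\subset G_p}$ be the Lubin-Tate tower if $D$ is split at $p$ and the Drinfeld tower otherwise, in both cases divided by the centre $\Q_p^\times$. It has a model over $F$, with a left action of $J$ and a right action of $G_p$. We use the following standard facts \cite{RZ,GH,Strauch,DLB}.
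\begin{enumerate}
\item The period map $\cM\to\PP^1$ is \'etale and $J$-equivariant, and its non-empty fibres are $G_p$-torsors. In the Drinfeld case its image is $\mathfrak H_p=\PP^1-\PP^1(\Q_p)$. The action of $J$ is locally analytic, and its Lie algebra acts by the vector fields on $\PP^1$.
\item The geometric components of $\cM$ form a torsor under $\Q_p^\times/\Q_p^{\times2}$, on which both groups act through the reduced norm.
\item Up to the action of the centre, $G'(\Q)\backslash\cM\times G(\A_f^p)$ is the supersingular locus $X^{\rm ss}$ of the tower of Shimura curves. This is compatible with the Hecke action and the rational structures. The period map is given by the horizontal trivialization of $\mathsf H$.
\end{enumerate}

Choose a point $y\in\cM(\C_p)$ and embeddings of $T_p$ in $J$ and $G_p$ such that $ty=yt$. Let $w_p$ be a coordinate on $\PP^1$ with zero at the period of $y$ and pole at the other fixed point of $T_p$. We require that $w_p(t^{-1}z)=\lambda(t)w_p(z)$. The points $y$, with their embeddings, are all conjugate under $J\times G_p$. Since $p$ does not split in $K$, the point $x$ is supersingular, and its complex multiplications embed $K$ in $D'$. After changing the identifications of the groups by inner automorphisms we may therefore assume that $x=[y,1]$ and that all the embeddings of $T$ are compatible. By the third fact, $w=\Omega_{K,p}w_p$ for some $\Omega_{K,p}\in\C_p^\times$.

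From now on representations have coefficients in $F$. Put
$$
\cS^m=\varinjlim_UH^0(\cM_U,\Omega^m),\qquad
\cF=\Hom_{G_p}(\pi_p^D,\cS^\ka),\qquad
\Sigma=\pi_p^{D'}\otimes V .
$$
Evaluation at a non-zero vector makes $\cF$ a Fr\'echet space, on which $J$ acts continuously. To $f^p\in\pi^p$ we attach functions $\Phi\colon[G']\to\cF$ and $\Phi'\colon[G']\to\Sigma^*$ by
$$
\Phi(h)(v)=h_p^{-1}\bigl((v\otimes h^pf^p)|_{\cM\times1}\bigr),\qquad
\langle\Phi'(h),v\otimes e\rangle=(h_pe\otimes v\otimes f^p)(h).
$$
The pair $\Psi=(\Phi,\Phi')$ satisfies $\Psi(hj)=j^{-1}\Psi(h)$ for $j\in J$. Replacing $f^p$ by $gf^p$ translates it on the right by $g$. The next two sections prove the following result.

\begin{thm}\label{th:free}
There is a $J$-stable subspace $W\subset\cF\oplus\Sigma^*$, depending only on $\pi$ and $D$, with the following properties.
\begin{enumerate}
\item It contains the values of $\Psi$ for all $f^p$.
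\item The action of $T_p$ extends to make $W$ a free $\Lambda$-module of rank $d$.
\item The projection $W\to\cF$ is injective if $\pi_p^D\neq0$. The projection $W\to\Sigma^*$ is injective if $D$ is ramified at $p$.
\end{enumerate}
\end{thm}

\subsection{Local functionals.}
For $s\in\cS^\ka$ let $b_r^y(s)$ be the $r$-th derivative of $s/dw_p^\ka$ with respect to $w_p$ at $y$. Let $\theta=\chi_p\lambda^n$ be a locally algebraic character of $T_p$. We define a linear form on $\cF\oplus\Sigma^*$ by
$$
\ell_\theta(\phi,\phi')=\begin{cases}
b^y_{n-\ka}(\phi(v_\chi))&\text{if }n\geq\ka,\\
\langle\phi',v_\chi\otimes e_n\rangle&\text{if }|n|<\ka,\\
b^y_{-n-\ka}((\ep'\phi)(\ep v_\chi))&\text{if }n\leq-\ka,
\end{cases}
$$
and by $\ell_\theta=0$ if there is no vector $v_\chi$. The map $z\mapsto t^{-1}zt$ fixes $y$ and multiplies $w_p$ by $\lambda(t)$. It follows that
\begin{equation}\label{eq:equiv}
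\ell_\theta\circ t=\theta(t)\,\ell_\theta\qquad(t\in T_p).
\end{equation}

\begin{lem}\label{le:nonzero}
Let $M\neq0$ be a $J$-stable subspace of $\cF$, let $v\in\pi_p^D$ be non-zero and let $r\geq0$. Then $b_r^y(\phi(v))\neq0$ for some $\phi\in M$.
\end{lem}

\begin{proof}
Otherwise $b_r^y(j\phi(v))=0$ for all $j\in J$, and we may differentiate in $j$. The vector fields $d/dw_p$ and $w_p^2d/dw_p$ turn $b^y_r$ into $b^y_{r+1}$ and $r(r+2\ka-1)b^y_{r-1}$. So every $\phi(v)$ vanishes on the component of $y$, and hence everywhere because $J$ is transitive on components. Since $v$ generates $\pi_p^D$, we get $M=0$.
\end{proof}

\subsection{A differential operator.}\label{se:bol}
Bol's operator $\partial\colon\Omega^{1-\ka}\to\Omega^\ka$ is the $(2\ka-1)$-th derivative in any projective coordinate. It is defined on $X_U$ and on $\cM$ and commutes with all the group actions. As a two-term complex it is quasi-isomorphic to the de Rham complex of $\Sym^{2\ka-2}\mathsf H$. Its kernel on $\cS^{1-\ka}$ is the tensor product of $V$ with the locally constant functions, so $G_p$ acts on it through characters of order at most two.

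Let $Z\subset\cM_U$ be a finite disjoint union of wide open curves, stable under a compact open subgroup of $J$. In the Lubin-Tate case $\cM_U$ is itself such a set, and in the Drinfeld case it is an increasing union of them. The cokernel of $\partial$ on $Z$ is $H(Z)=H^1_{\rm dR}(Z)\otimes V$. The first factor is finite-dimensional \cite{Col89}. The group acts smoothly on it, since the Lie algebra acts trivially by Cartan's formula. We call a linear form on $\cF$ \emph{cohomological} if it is a sum of forms that factor through maps $\phi\mapsto[\phi(v)]\in H(Z)$.

\begin{lem}\label{le:sharp}
There is a $J$-linear map $\xi\mapsto\xi^\sharp$ from cohomological forms to $\Sigma$ such that $\xi\circ\Phi=\langle\Phi',\xi^\sharp\rangle$ for all $f^p$.
\end{lem}

\begin{proof}
The assignment $f^p\mapsto\xi\circ\Phi$ is an equivariant map from $\pi^p$ to the functions on $[G']$ that are smooth outside $p$ and locally algebraic of type $V$ at $p$. These functions form the sum of the spaces $\pi'_f\otimes V$, over the automorphic representations $\pi'$ of $G'$ with $\pi'_\infty=V$. By strong multiplicity one, the space of such maps is $\Sigma$.
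\end{proof}

\section{Expansions on the Lubin-Tate tower}
In this section $D$ is split at $p$. Thus $\pi_p^D=\pi_p$ and $J$ is compact.

\subsection{The boundary.}
The space $\cM_{U_0}$ is the generic fibre of two copies of $\mathrm{Spf}\,\cO[[u]]$, where $u$ lifts the Hasse invariant. For $s\in\cS^\ka$ let $\|s\|=\sup|s/du^\ka|$. The group $J$ preserves the pointwise norm $|s/du^\ka|$. By the Kodaira-Spencer isomorphism, each element of $G_p$ changes it by a bounded factor. Let $\cF^b\subset\cF$ be the space of homomorphisms with values in the bounded sections. It contains the values of $\Phi$, because the locus of good reduction is quasi-compact. In particular $\cF^b\neq0$.

We use the theory of the canonical subgroup \cite[chapter 3]{Katz}. Let $\cA$ be the product, over the two discs, of the $p$-adic completions of $\cO((u))$. Put $\cE=\cA[1/p]$ and $E=\cA/\varpi$. Division by the canonical subgroup is defined for $|u|$ close to $1$. It induces an endomorphism $\varphi$ of $\cA$ which exchanges the factors and commutes with $J$. It is defined over an unramified ring and lifts the relative Frobenius. Hence $\psi=p^{-1}\Tr_{\cA/\varphi\cA}$ is a projector of $\cA$ onto $\varphi\cA$, and $E=E^p\oplus E^{\psi=0}$. Let $\omega$ be a scalar multiple of $d\varphi(u)$ that generates $\cA\,du$. The integral $\ka$-differentials killed by the trace $\Tr_\varphi$ along $\varphi$ form the $J$-module
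$$
\cH=\cA^{\psi=0}\,\omega^\ka .
$$

Consider the sets of points of the tower where $|u|>1-\delta$ and the first basis vector of the Tate module generates the canonical subgroup of order $p^m$. Here $\delta$ is small in terms of $m$. These sets generate a filter, which is stable under $J$, $P\cap U_0$ and $\sa^{\pm1}$, and hence under $P$. The element $\sa$ covers $\varphi$. Let $|s|_\infty$ be the upper limit of $|s/du^\ka|$ along the filter. Each element of $P$ is bounded for this seminorm, and the maximum principle gives
\begin{equation}\label{eq:max}
\|s\|=\max_{g\in U_0}|gs|_\infty .
\end{equation}

Let $v_0\in\pi_p$ be a non-zero vector whose Kirillov function is a multiple of $1_{\Z_p^\times}$. It is fixed by some $\Gamma_0(p^m)$ and killed by the Hecke operator $U_p$. It generates under $P$ the kernel $\pi_p(N)$ of the map to the Jacquet module. The space $\cF^b$ is a Banach space for the norm $\|\phi(v_0)\|$. Pulling $\phi(v_0)$ back along the canonical subgroup gives a section $s_\phi$ on the two boundary annuli, where $U_p$ becomes $\Tr_\varphi$. So $s_\phi\in\cH[1/p]$, and its Gauss norm is $|\phi(v_0)|_\infty$. The map $\phi\mapsto s_\phi$ is $J$-linear. It is injective because $\cM_{\Gamma_0(p^m)}$ has only one component over each disc.

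\begin{lem}\label{le:strict}
The norms $\|\phi(v_0)\|$ and $|\phi(v_0)|_\infty$ on $\cF^b$ are equivalent.
\end{lem}

\begin{proof}
Call $v\in\pi_p$ \emph{controlled} if $|\phi(v)|_\infty$ is bounded by a constant times $|\phi(v_0)|_\infty$ on some closed subspace of finite codimension in $\cF^b$. It suffices to prove that every vector is controlled. Indeed, by \eqref{eq:max} the injective map $\phi\mapsto s_\phi$ is then bounded below on such a subspace. So its image is closed, and the open mapping theorem applies.

The controlled vectors form a $P$-stable subspace containing $\pi_p(N)$. Suppose that it is proper. The quotient is finite-dimensional, so it contains an eigenvector for the diagonal torus. By averaging a lift we get an uncontrolled vector $v$ such that $P\cap U_0$ acts on $v$ by a character of finite order $e$, and $(1-\alpha\sa)v$ is controlled for some $\alpha\in F$.

Consider the germs along the filter of bounded sections that transform by this character. They are not all zero, and $\sa$ preserves them. So there is one, $s$, that is non-zero over both discs. Germs of bounded functions on a boundary annulus form a field. Hence any other germ $s'$ is $as$, with $a=s's^{e-1}/s^e\in\cE$, and $|s'|_\infty$ is equivalent to $|a|$. In these terms $1-\alpha\sa$ is the operator $1-b\varphi$ on $\cE$, for some $b\in\cE$.

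Composing it with $1+b\varphi$ gives $1-b'\varphi^2$, which preserves the two factors. On a factor where $|b'|\neq1$ this operator is bounded below. Where $|b'|=1$, its reduction has a kernel of dimension at most one, since only the constants of $k((u))$ are fixed by $\varphi^2$. So it is isometric on the hyperplane where a suitable Laurent coefficient vanishes. Thus $1-b\varphi$ is bounded below on a closed subspace of finite codimension. Then $v$ is controlled, a contradiction.
\end{proof}

\subsection{The action of the torus.}
For $a\in E$ let $\ord(a\omega^\ka)=\ord(a)$ be the smaller of the two $u$-adic valuations. The number of vertices fixed by $\gamma_i$ is
\begin{equation}\label{eq:count}
m_i=\sum_{j\leq i}|S_j|=\frac p{p-1}\,|\Delta|\,[\Gamma:T_i]+O(1).
\end{equation}

\begin{lem}\label{le:shift}
There is a constant $c_1$ such that, for all large $i$ and all non-zero $s\in\cH/\varpi$,
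$$
\ord((\gamma_i-1)s)\leq\ord(s)+m_i+c_1 .
$$
\end{lem}

\begin{proof}
Put $h=\gamma_iu-u$. We first check that $h\bmod\varpi$ has order $m_i$ on each disc. This is a form of a theorem of Keating \cite{Keating}. The reduction is not zero, for otherwise $\gamma_i$ would lift to the universal formal group in characteristic $p$, whose generic fibre has height one. By Weierstrass preparation its order is the number of fixed points of $\gamma_i$ in the disc. These lie over the two fixed points of $\gamma_i$ in $\PP^1$, and they are simple because $\lambda(\gamma_i)\neq1$. Each of the two fibres is the vertex set of the tree, so there are $2m_i$ fixed points in all. The normalizer of $T_p$ preserves them and permutes the discs transitively. This proves the claim.

Now work on one disc, with $s=a\omega^\ka$. Both $\gamma_ia-a-h\,da/du$ and $a(\gamma_i\omega/\omega-1)=a\,\varphi(dh/du)$ have order at least $\ord(a)+2(m_i-1)$. Thus $(\gamma_i-1)s=h\,(da/du)\,\omega^\ka$ up to terms of that order. The map $d/du$ is $E^p$-linear with kernel $E^p$, so it is injective on the finite-dimensional space $E^{\psi=0}$. Therefore $\ord(da/du)\leq\ord(a)+c_1$ on that space. The lemma follows as soon as $m_i>c_1+2$.
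\end{proof}

\begin{pro}\label{pr:LT}
The space $\cF^b$ is a free $\Lambda$-module of rank two.
\end{pro}

\begin{proof}
Let $M=\{\phi\in\cF^b: s_\phi\in\cH\}$. By lemma \ref{le:strict} it is bounded for $\|\cdot\|$ and closed in $\cF$. By Montel's theorem it is compact in $\cF$, and so it is a compact $\cO[[T_p]]$-module. The $s_\phi$ with $\phi\in M$ are uniformly bounded on a fixed annulus, so their reductions have poles of bounded order. Hence $M/\varpi\to\cH/\varpi$ is a continuous injection. The same holds for the eigenspaces $M_\eta$ and $\cH_\eta$ of a character $\eta$ of $\Delta$.

\emph{The rank is at most two.} The element $z=\prod_{\zeta\in\Delta}\zeta\varphi(u)$ is fixed by $\Delta$, and its reduction has order $p|\Delta|$ on both discs. So $\cH$ has rank $2(p-1)|\Delta|$ over the completion of $\cO((z))$. The action of $\Delta$ on $\cH[1/p]$ is semilinear over $\varphi\cE$, and the stabilizer of each factor of $\varphi\cE$ acts faithfully on it. By Galois descent and the normal basis theorem all the $\cH_\eta$ have the same rank, namely $2(p-1)$. Consequently, the quotient of a compact subspace of $\cH_\eta/\varpi$ by its elements of order at least $l$ has dimension at most $\nu l+O(1)$ as $l\to\infty$, where
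$$
\nu=\frac{2(p-1)}{p|\Delta|}.
$$

Fix a large $i$ and put $Y=\gamma_i-1$. By lemma \ref{le:shift}, $M_\eta/\varpi$ is torsion-free over $k[[Y]]$. Let $H$ be a free submodule of finite rank $r$. Since $YH$ is open in $H$, it contains the elements of $H$ of order at least some $l_0$. By the lemma and induction, $Y^jH$ contains those of order at least $l_0+j(m_i+c_1)$. Thus $rj\leq\nu j(m_i+c_1)+O(1)$ for all $j$. With \eqref{eq:count} this gives
$$
r\leq\nu(m_i+c_1)=2[\Gamma:T_i]+O(1),
$$
where the last error is independent of $i$. A compact torsion-free $k[[Y]]$-module is a product of copies of $k[[Y]]$, so $M_\eta/\varpi$ is finite and free. Letting $i\to\infty$, we see that its rank over $k[[\Gamma]]$ is at most two. By Nakayama's lemma $M_\eta$ is free of the same rank over $\cO[[\Gamma]]$.

\emph{The rank is at least two.} All but finitely many smooth characters of $T_p$ occur in $\pi_p$. So we can choose an eigenvector $v$ of character $\theta^{-1}$, with $\theta|_\Delta=\eta$ and $\theta^2\neq1$. The $\phi\in\cF^b$ for which $\phi(v)$ lies in the image of $\partial$ form a $J$-stable $\Lambda$-submodule $M'$ of finite codimension. It is non-zero, because $\cF^b$ is non-zero and torsion-free. Since $\theta^2\neq1$, for $\phi\in M'$ there is a unique $s$ of character $\theta^{-1}$ under $T_p\subset G_p$ with $\partial s=\phi(v)$.

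The point $\bar y=\ep'y\ep$ satisfies $t\bar y=\bar yt$ and $w_p(\bar y)=\infty$. The expansions of $s$ at $y$ and $\bar y$ have the form
$$
\sum_{m\geq1-\ka}a_m^+w_p^m\,(dw_p/w_p)^{1-\ka},\qquad
\sum_{m\leq\ka-1}a_m^-w_p^m\,(dw_p/w_p)^{1-\ka}.
$$
As in \eqref{eq:equiv}, $a_0^+$ and $a_0^-$ are linear forms on $M'$ of character $\theta$. Suppose that $a_0^+$ is a multiple of $a_0^-$. Differentiating this relation along $J$ and applying $(d/dw_p)^\ka$, we get $a_\ka^+=0$. This says that $b_0^y(\phi(v))=0$ on $M'$, against lemma \ref{le:nonzero}. By symmetry $a_0^-$ is not a multiple of $a_0^+$. So the free module $M'_\eta$ has a fibre of dimension at least two.
\end{proof}

\subsection{From the indefinite to the definite algebra.}
The proof of the next result uses Coleman's method \cite{Col96}.

\begin{pro}\label{pr:notexact}
If $\pi_p$ is special or supercuspidal, some form in $\pi_p\otimes\pi^p$ is not in the image of $\partial$ on $X^{\rm ss}$.
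\end{pro}

\begin{proof}
Suppose the contrary, and fix a small level outside $p$. Let $H^1$ denote hypercohomology of the complex $\partial$ on Berkovich spaces. Let $Y$ be the closed complement of $X^{\rm ss}$, and let $X_0\supset Y_0$ be the curve and this locus at level prime to $p$. Near $Y_0$, the canonical subgroup gives a section of the curve of level $\Gamma_0(p^m)$ and a map $\varphi$ of degree $p$.

Let $\pi_p$ be supercuspidal. Cusp forms inject into $H^1(X_U)$. By assumption the classes of our forms come from cohomology with supports in $Y$. So $\pi_p$ is a subquotient of the smooth representation $\varinjlim H^1_Y(X_U)$, the limit being over the levels at $p$. Being supercuspidal, it is a subrepresentation. The position of the canonical subgroup cuts $Y$ into open and closed pieces, and makes this limit the space of sections of an equivariant sheaf on $\PP^1(\Q_p)$. The germ of $v_0$ at the point fixed by $P$ is not zero. Otherwise all of $\pi_p=\pi_p(N)$ would vanish there, and then everywhere. By excision we obtain a non-zero class in $H^1_{Y_0}(X_0)$ killed by $\Tr_\varphi$. But this space is finite-dimensional and $\Tr_\varphi\circ\varphi^*=p$, so $\Tr_\varphi$ is bijective on it. This is a contradiction.

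Let $\pi_p$ be special. A quadratic twist multiplies forms by a locally constant function, so we may assume that $\pi_p$ is the Steinberg representation. A new vector at $p$ gives a form $f\neq0$ on a Hecke stable neighbourhood $Z$ of $Y_0$, with $\Tr_\varphi f=f$, which is exact on $Z\cap X^{\rm ss}$. By the Mayer-Vietoris sequence its class in $H^1(Z)$ comes from $H^1(X_0)$. The Hecke eigenvalues of $\pi$ do not occur in $H^1(X_0)$, by the Eichler-Shimura isomorphism and strong multiplicity one. So $f=\partial s$ on $Z$, and $f=\partial\Tr_\varphi^js$ on the affinoid $Y_0$ for all $j$. There $\Tr_\varphi$ has norm at most $|p|$ on $\Omega^{1-\ka}$, because $\varphi$ lifts Frobenius and $1-\ka\leq0$. Hence $f=0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{th:free} when $D$ is split at $p$]
If $\pi_p$ is a principal series then $\Sigma=0$, and we take $W=\cF^b$. Otherwise the map $\xi\mapsto\xi^\sharp$ of lemma \ref{le:sharp} is non-zero by proposition \ref{pr:notexact}. Its target is irreducible. Its source is semisimple, being a locally algebraic representation of the compact group $J$. So it has a $J$-linear section. The transpose $\beta\colon\cF\to\Sigma^*$ of that section satisfies $\beta\circ\Phi=\Phi'$. We take for $W$ the graph of $\beta$ over $\cF^b$ and apply proposition \ref{pr:LT}.
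\end{proof}

\section{Expansions on the Drinfeld tower}
In this section $D$ is ramified at $p$. Thus $J=\PGL_2(\Q_p)$ and $\Sigma=\pi_p\otimes V$.

\subsection{Representations modulo $p$.}
The restriction of representations of $J$ to a non-split torus has been studied by Morra, by Dospinescu, and by Chen and Wang; see \cite{CW}, where the multiplicities $1$ and $2$ below are obtained for $p\geq5$. We need a statement for all $p$. The division by parity in the proof is the one used by Darmon and Iovita \cite{DI}. Put $Y=\gamma-1$.

\begin{lem}\label{le:modp}
Let $\bar\pi$ be an absolutely irreducible smooth representation of $J$ over $k$. Its dual $\bar\pi^\vee$ is finitely generated over $k[[Y]]$, and $\bar\pi^\vee[1/Y]$ is free over $k((Y))[\Delta]$. The rank is $0$ for a character, $1$ for a principal or special series, and $2$ for a supersingular representation.
\end{lem}

\begin{proof}
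The first two cases are clear, since $T_p$ acts simply transitively on $\PP^1(\Q_p)$. A supersingular $\bar\pi$ is the cokernel of the Hecke operator on the compact induction from $U_0$ of a twist of $\Sym^rk^2$, with $r<p$ \cite{Breuil}. So $\bar\pi^\vee$ is the kernel of the dual operator on $\prod_iD_i$, where $D_i$ is the sum over $S_i$ of spaces of binary forms of degree $r$.

Along an edge, this operator evaluates a form at the point of $\PP^1(\mathbb F_p)$ given by the edge, and multiplies the value by the $r$-th power of the linear form given by the edge at its other end. Any $r+1$ of these evaluations are independent, and so are any $r+1$ of these powers. Hence the equation on $S_i$, for $i\geq1$, is
$$
\mathsf T^-h_{i+1}+\mathsf T^+h_{i-1}=0,
$$
with $\mathsf T^-\colon D_{i+1}\to D_i$ surjective and $\mathsf T^+\colon D_{i-1}\to D_i$ injective.

For large $i$ the element $\gamma_i$ acts at each vertex of $S_i$ by a single Jordan block. Thus $D_i\simeq k[\Delta][Y]/Y^{a_i}$ with $a_i=(r+1)[\Gamma:T_i]$. Comparing dimensions, we find that in $D_i$
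$$
\ker\mathsf T^-=Y^{a_{i-1}}D_i,\qquad
\mathrm{im}\,\mathsf T^+=Y^{a_i-a_{i-1}}D_i .
$$
Fix a large $j$ and consider the solutions $(h_j,h_{j+2},\dots,h_i)$. Such a solution is determined by $h_i$ and can always be continued. By induction the possible $h_i$ form a submodule $Y^{b_i}D_i$, with $b_j=0$ and $b_{i+2}=b_i+a_{i+1}-a_i\leq a_{i+1}$. So the infinite solutions form an inverse limit, with surjective maps, of modules $k[\Delta][Y]/Y^{a_i-b_i}$ with $a_i-b_i\to\infty$. This limit is free of rank one over $k[[T_p]]$. Finally $\bar\pi^\vee$ maps to the sum of the limits for $j$ and $j+1$, with finite kernel and cokernel.
\end{proof}

\subsection{Unitary completions.}
Fix $f^p\neq0$ and a small open subgroup $U^p$ that fixes it. The continuous functions on $[G']/U^p$ form an admissible unitary Banach representation $\cC$ of $J$. Let $\Pi\subset\cC$ be the closure of the functions $\langle\Phi',v\rangle$, $v\in\Sigma$. As a completion of $\Sigma$ it does not depend on $f^p$, because $\pi^p$ is irreducible. Its continuous dual $\Pi^*\subset\Sigma^*$ contains the values of $\Phi'$. Each vector of $\Pi$ is the image of $f^p$ under an equivariant map from $\pi^p$ to the functions on $[G']$. So, as in lemma \ref{le:sharp}, the locally algebraic vectors of type $V$ in $\Pi$ are exactly $\Sigma$.

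We quote three results from the $p$-adic Langlands correspondence. They hold for every $p$.
\begin{enumerate}
\item[(a)] To an absolutely irreducible two-dimensional representation $\rho$ of $\mathrm{Gal}(\Qb_p/\Q_p)$ with cyclotomic determinant corresponds an absolutely irreducible admissible unitary representation $\Pi(\rho)$ of $J$. It is not a subquotient of a unitary principal series. Its reduction has finite length. Apart from characters, the constituents are one supersingular representation, or two that are principal or special series \cite{CDP}.
\item[(b)] Each $g\in\mathrm{Gal}(\Qb_p/\Q_p)$ defines a functorial continuous endomorphism $\mathsf t(g)$ of the admissible unitary representations of $J$. A representation on which $\mathsf t=\tr\rho$, with $\rho$ as in (a), is a finite sum of copies of $\Pi(\rho)$ \cite[theorems 1.2 and 7.1]{PT}.
\item[(c)] Let $\pi'$ be an automorphic representation of $G'$, with $\pi'_\infty=V'$ and local Galois representation $\rho'_p$. Suppose that $\pi'_p$ is the principal series of $(\mu,\mu^{-1})$. If $\rho'_p$ is reducible, the universal unitary completion of $\pi'_p\otimes V'$ is a unitary principal series \cite[proposition 2.2.1]{BE}. If $\rho'_p$ is irreducible and $\mu^2\neq1$, it is $\Pi(\rho'_p)$ \cite{BB}. In both cases $\mathsf t=\tr\rho'_p$ on it. Here $\pi'_p$ and $\rho'_p$ are matched by \cite{TSaito}.
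\end{enumerate}

\begin{lem}\label{le:lgc}
If $\rho_p$ is absolutely irreducible, then $\Pi\simeq\Pi(\rho_p)$.
\end{lem}

\begin{proof}
We follow an argument of Pan \cite[\S3.5]{Pan}. The completed Hecke algebra of $\cC$ carries a Galois pseudocharacter $\mathsf t'$, which specializes to the traces of the representations attached to classical eigenforms. We claim that $\mathsf t=\mathsf t'$ on $\mathrm{Gal}(\Qb_p/\Q_p)$.

Let $\vartheta$ be the $U_0$-type of the principal series $(\mu,\mu^{-1})$, for some $\mu$ with $\mu^2$ ramified. Algebraic functions are dense in the continuous functions on $U_0$. So, as $V'$ varies, the closed span of the matrix coefficients of the $\vartheta\otimes V'$ is a non-zero translation invariant ideal, and hence everything. Now $[G']/U^p$ is a finite union of copies of $U_0$. Therefore the subrepresentations $\pi'_p\otimes V'$ with $\vartheta\subset\pi'_p$ span a dense subspace of $\cC$. On their closures $\mathsf t=\mathsf t'$ by (c), which proves the claim.

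By (b), $\Pi$ is a finite sum of copies of $\Pi(\rho_p)$. There is only one, because its space $\Sigma$ of locally algebraic vectors of type $V$ is irreducible.
\end{proof}

\begin{pro}\label{pr:Dr}
The space $\Pi^*$ is a free $\Lambda$-module of rank $d$.
\end{pro}

\begin{proof}
Suppose that $\rho_p$ is reducible. Then either $\pi_p$ is a principal series, or $\ka=1$ and $\pi_p$ is special. In the second case the universal completion of $\Sigma$ is a twist of the continuous Steinberg representation, since the characteristic function of a ball generates the standard lattice. In both cases a unitary principal series maps to $\Pi$ with dense image. So $\Pi^*$ is isomorphic to an ideal of $\Lambda$. Every character of $\Delta$ occurs in $\Sigma$, so this ideal is free of rank one.

Now let $\Pi=\Pi(\rho_p)$ and let $M$ be the unit ball of $\Pi^*$. By (a) and lemma \ref{le:modp}, $M/\varpi$ is finitely generated over $k[[Y]]$ and becomes free of rank two over $k((Y))[\Delta]$. By Nakayama's lemma $M$ is finitely generated, and its localization at the prime $\varpi$ of $\cO[[\Gamma]]$ is free of rank two over $\cO[[\Gamma]]_{(\varpi)}[\Delta]$. It remains to show that $\Pi^*$ has no torsion.

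If it has, then after enlarging $F$ there is a $T_p$-eigenvector $m\in M$ with reduction $\bar m\neq0$. In a suitable basis $J=\bigcup_{i\geq0}U_0\sa^iT_p$. Let $\xi\in K_p-\Q_p$. As a matrix it has non-zero off-diagonal entries, so every element of $N$ is the limit of $\sa^i(1+p^ib\xi)\sa^{-i}$ for some $b\in\Q_p$. Hence any weak limit point of the $\sa^im$ is fixed by $N$. The space $(\Pi^*)^N$ is finite-dimensional, because $\Sigma_N$ is. It is therefore zero, since a $P$-eigenvector would embed $\Pi$ in a unitary principal series. As $M$ is weakly compact, $gm\to0$ weakly when $g\to\infty$ in $J$.

Thus for each of finitely many generators $v$ of the reduction of $\Pi$, the locally constant function $g\mapsto\langle g\bar m,v\rangle$ has compact support. It follows that an open subgroup of $J$ fixes $\bar m$. All translates of $\bar m$ then lie in the $k[[Y]]$-torsion of $M/\varpi$, which is finite. This contradicts $g\bar m\to0$.
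\end{proof}

\subsection{From the definite to the indefinite algebra.}
The first part of the next proof is the usual estimate of Amice-V\'elu and Vishik.

\begin{lem}\label{le:bounded}
Let $\phi\in\cF$ have a bounded $J$-orbit and be killed by every cohomological form. Then $\phi=0$.
\end{lem}

\begin{proof}
First let $a(z)\,dz^m$ be a section on $\mathfrak H_p$ with bounded orbit. Then $|a(z)|\,\mathrm{dist}(z,\Q_p)^m$ is bounded, say by $c_2$. Assume that $m\leq0$, or that $m=\ka$ and the section is in the image of $\partial$. In both cases the polar part $\sum c_i(z-b)^{-i}$ of $a$ along a ball $b+p^j\Z_p$ has only terms with $i>m$, and $|c_i|\leq c_2|p|^{j(i-m)}$. The polar part along a given ball is the sum of those along its sub-balls of radius $|p|^j$. Letting $j\to\infty$ shows that it is zero. The same applies to all translates, so the section extends to $\PP^1$. It is then zero if $m>0$ and constant if $m=0$. If $m<0$ it vanishes on $\Q_p$ by the bound, and so is zero.

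Now let $v\in\pi_p^D$ and let $U\subset G_p$ be a normal open subgroup that fixes it. The kernels of $\partial$ on the sets $Z$ are finite-dimensional. So a section that is exact on each $Z$ is exact on $\cM_U$. In particular the image of $\partial$ is closed and contains $\phi(v)$. If $\pi_p^D$ is a character, then $\phi(v)$ is a locally constant function times an exact section on $\mathfrak H_p$, and so it vanishes. Otherwise $\partial$ is injective on the $\pi_p^D$-isotypic part. By the open mapping theorem $\phi(v)=\partial s$ where $s$ has a bounded orbit. Apply the first paragraph to the coefficients of the characteristic polynomial of $s$ over $\mathfrak H_p$. We find that $s$ is zero if $\ka>1$ and locally constant if $\ka=1$. Hence $\phi(v)=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{th:free} when $D$ is ramified at $p$]
The function $\Phi$ is continuous on a compact space. So $m\mapsto\int\Phi\,dm$ is a $J$-linear map $\cC^*\to\cF$, and its values have bounded orbits. If $m$ kills $\Pi$, then $\int\Phi\,dm$ is killed by the cohomological forms by lemma \ref{le:sharp}, and vanishes by lemma \ref{le:bounded}. We obtain $\alpha\colon\Pi^*\to\cF$ with $\alpha\circ\Phi'=\Phi$. By translation this identity holds for all $f^p$. We take for $W$ the graph of $\alpha$ and apply proposition \ref{pr:Dr}.

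If $\pi_p^D\neq0$ then $\alpha\neq0$. Also $\Pi$ is then irreducible, being either $\Pi(\rho_p)$ or a twist of the continuous Steinberg representation. The kernel of $\alpha$ is weakly closed and $J$-stable, so it is zero.
\end{proof}

\section{$p$-adic interpolation}
Choose a basis $(\phi_i)_{i\leq d}$ of $W$ over $\Lambda$ and put
$$
A_i(\theta)=\ell_\theta(\phi_i).
$$
For a $d$-tuple $\mu=(\mu_i)$ of measures on $\cG$ and for $\chi\in\cX$ let
$$
\cL_\mu(\chi)=\sum_{i=1}^dA_i(\wh\chi_p)\int_\cG\wh\chi\wh\chi_0^{-1}\,d\mu_i .
$$
Call a range \emph{full} if it contains infinitely many $\chi\in\cX$ of root number $+1$.

\begin{thm}\label{th:main}
Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A)$ with $\pi_\infty$ the discrete series of weight $2\ka\geq2$. Let $K$ be an imaginary quadratic field, $p$ a prime that does not split in $K$, and $\cX$ the family of an anticyclotomic character $\chi_0$. Let $D$ and $d\leq2$ be as in \S\ref{se:quat}.
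\begin{enumerate}
\item There are bounded measures $\mu_1,\dots,\mu_d$ on $\cG$, and for each of the three ranges there are $c\in\C^\times$, $\sigma\in T(\A_f)$ and $\Omega_p\in\C_p^\times$, such that \eqref{eq:main} holds in $\Qb$ for every $\chi\in\cX$.
\item The vector $(A_i(\wh\chi_p))_i$ is non-zero if and only if $\chi$ has root number $+1$.
\item The functions $A_i$ can be chosen to depend only on $\pi$, $D$ and $K_p$. If $D$ is split at $p$, their values in the outer ranges can be chosen to depend only on $\pi_p$, $\ka$ and $K_p$.
\item For any non-zero $d$-tuple $\mu$ of measures, $\cL_\mu(\chi)\neq0$ for infinitely many $\chi$ in each full range. In particular the values of $\cL_\mu$ in one full range determine $\mu$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $f^p$ as in proposition \ref{pr:wald}, and let $\chi\in\cX$ and $\theta=\wh\chi_p$. The kernel of $\theta$ on $\Lambda$ is generated by the elements $t-\theta(t)$, after extension of scalars. So by \eqref{eq:equiv} the form $\ell_\theta$ is $\Lambda$-linear through $\theta$. Let $t_1,\dots,t_h\in T(\A_f^p)$ represent the cokernel of $T_p\to\cG$. By theorem \ref{th:free} we can write $\Psi(t_a)=\sum_i\mu_{a,i}\phi_i$ with $\mu_{a,i}\in\Lambda$. Define $\mu_i$ on continuous functions $\nu$ by
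\begin{equation}\label{eq:measure}
\int_\cG\nu\,d\mu_i=\frac1h\sum_a\int_{T_p}(\nu\wh\chi_0)(t_at)\,d\mu_{a,i}(t).
\end{equation}
The function $\ell_\theta(\Psi(t))\wh\chi(t)$ on $[T]$ is invariant under $T_pT^c$. Hence
$$
\cL_\mu(\chi)=\frac1h\sum_a\ell_\theta(\Psi(t_a))\chi(t_a)
=\int_{[T]}\ell_\theta(\Psi(t))\wh\chi(t)\,dt .
$$
If the root number is $-1$, both sides of \eqref{eq:main} vanish. Suppose that it is $+1$. By the definitions, the last integral is $I(\chi)$ if $|n|<\ka$, and $\Omega_{K,p}^{n}I(\chi)$ if $n\geq\ka$. For $n\leq-\ka$ put $\sigma_0=\ep'\ep\in T(\A_f^p)$. Invariance under $G'(\Q)$ gives $\Phi(\ep t)=\ep'\Phi(\sigma_0t)$ for $t\in T(\A_f^p)$, so the integral is $\chi(\sigma_0)\Omega_{K,p}^{-n}I(\chi)$. Part 1 now follows from proposition \ref{pr:wald}.

Part 2 follows from lemma \ref{le:nonzero} in the outer ranges, and from the irreducibility of $\Sigma$ in the middle one.

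For part 3, the module $W$ depends only on $\pi$ and $D$. If $D$ is split at $p$ it projects isomorphically onto $\cF^b$, which depends only on $\pi_p$ and $\ka$. The only other global data in $\ell_\theta$ are $\ep$ and $\ep'$. Replace them at $p$ by involutions chosen locally. This multiplies $\ell_\theta^2$ by $\chi_p(t)\lambda(t')^n$, where $t,t'\in T_p$ depend only on the range. That factor is absorbed by $\sigma$ and $\Omega_p$.

For part 4, let $Z_0$ be the kernel of $T_p\to\cG$. Any non-zero $\mu$ arises by \eqref{eq:measure} from elements $\psi_a=\sum_i\mu_{a,i}\phi_i$, not all zero, on which $Z_0$ acts by $\wh\chi_0$. If $\theta\neq\wh\chi_0$ on $Z_0$ then $\ell_\theta(\psi_a)=0$. Every other locally algebraic $\theta$ is $\wh\chi_p$ for exactly $h$ characters $\chi\in\cX$, and their values $\cL_\mu(\chi)$ determine the $\ell_\theta(\psi_a)$ by Fourier inversion. Suppose that $\cL_\mu$ vanishes at almost all characters of a full range, and choose $\psi_a\neq0$. Multiplying it by a suitable non-zero polynomial in $\gamma$ gives a non-zero $(\phi,\phi')\in W$ killed by all the $\ell_\theta$ of that range.

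If the range is an outer one, then $\pi_p^D\neq0$. The $T_p$-eigenvectors span $\pi_p^D$, so all the $\phi(v)$, or all the $(\ep'\phi)(v)$, have zero expansion at $y$. Since $G_p$ is transitive on components, $\phi=0$. If the range is the middle one, then $\pi_p^{D'}$ is infinite-dimensional and $D$ is ramified at $p$. The vectors $v_\chi\otimes e_n$ span $\Sigma$, so $\phi'=0$. Either conclusion contradicts theorem \ref{th:free}.3.
\end{proof}

Let $\xi$ be an anticyclotomic character trivial on $T^c$. For $\chi=\chi_0\xi^r$ the integrals in \eqref{eq:main} are the $r$-th moments of the images of the $\mu_i$ under $\wh\xi$. This is the form in which the split case is stated in \cite{Mori}. Parts 1 and 4 also give a statement in which the $A_i$ do not appear.

\begin{cor}\label{cor:nonvan}
If $L(\pi_K\otimes\chi,\frac12)\neq0$ for one $\chi\in\cX$, of any weight, then the same holds for infinitely many $\chi\in\cX$ in each full range.
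\end{cor}

\begin{thebibliography}{99}

\bibitem{AI} F.~Andreatta and A.~Iovita. Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field. arXiv:1905.00792.

\bibitem{BB} L.~Berger and C.~Breuil. Sur quelques repr\'esentations potentiellement cristallines de $\mathrm{GL}_2(\Q_p)$. {\em Ast\'erisque}, 330, 2010.

\bibitem{BD} M.~Bertolini and H.~Darmon. Heegner points on Mumford-Tate curves. {\em Invent. Math.}, 126, 1996.

\bibitem{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna. Generalized Heegner cycles and $p$-adic Rankin $L$-series. {\em Duke Math. J.}, 162, 2013.

\bibitem{Breuil} C.~Breuil. Sur quelques repr\'esentations modulaires et $p$-adiques de $\mathrm{GL}_2(\Q_p)$, I. {\em Compositio Math.}, 138, 2003.

\bibitem{BE} C.~Breuil and M.~Emerton. Repr\'esentations $p$-adiques ordinaires de $\mathrm{GL}_2(\Q_p)$ et compatibilit\'e local-global. {\em Ast\'erisque}, 331, 2010.

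\bibitem{Brooks} E.~H.~Brooks. Shimura curves and special values of $p$-adic $L$-functions. {\em Int. Math. Res. Not.}, 2015.

\bibitem{BKNO} A.~Burungale, S.~Kobayashi, K.~Nakamura and K.~Ota. A local sign decomposition for symplectic self-dual Galois representations of rank two. arXiv:2508.17776.

\bibitem{CW} Y.~Chen and H.~Wang. Homological branching laws for $p$-adic and mod $p$ representations of $\mathrm{GL}_2$ over a $p$-adic field. arXiv:2610.29629.

\bibitem{CH} M.~Chida and M.-L.~Hsieh. Special values of anticyclotomic $L$-functions for modular forms. {\em J. reine angew. Math.}, 741, 2018.

\bibitem{Col89} R.~Coleman. Reciprocity laws on curves. {\em Compositio Math.}, 72, 1989.

\bibitem{Col96} R.~Coleman. Classical and overconvergent modular forms. {\em Invent. Math.}, 124, 1996.

\bibitem{CDP} P.~Colmez, G.~Dospinescu and V.~Pa\v{s}k\=unas. The $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\Q_p)$. {\em Cambridge J. Math.}, 2, 2014.

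\bibitem{DI} H.~Darmon and A.~Iovita. The anticyclotomic main conjecture for elliptic curves at supersingular primes. {\em J. Inst. Math. Jussieu}, 7, 2008.

\bibitem{DLB} G.~Dospinescu and A.-C.~Le~Bras. Rev\^etements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique. {\em Ann. of Math.}, 186, 2017.

\bibitem{FW} Y.~Fan and X.~Wan. $p$-adic Waldspurger formula for non-split primes and converse of Gross-Zagier and Kolyvagin theorem. arXiv:2304.09806.

\bibitem{Franc} C.~Franc. {\em Nearly rigid analytic modular forms and their values at CM points}. PhD thesis, McGill University, 2011.

\bibitem{GH} M.~Hopkins and B.~Gross. Equivariant vector bundles on the Lubin-Tate moduli space. {\em Contemp. Math.}, 158, 1994.

\bibitem{Hsieh} M.-L.~Hsieh. Special values of anticyclotomic Rankin-Selberg $L$-functions. {\em Doc. Math.}, 19, 2014.

\bibitem{Katz} N.~Katz. $p$-adic properties of modular schemes and modular forms. In {\em Lecture Notes in Math.} 350, 1973.

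\bibitem{Keating} K.~Keating. Lifting endomorphisms of formal $A$-modules. {\em Compositio Math.}, 67, 1988.

\bibitem{Kriz} D.~Kriz. {\em Supersingular $p$-adic $L$-functions, Maass-Shimura operators and Waldspurger formulas}. Annals of Math. Studies 212, 2021.

\bibitem{LZZ} Y.~Liu, S.~Zhang and W.~Zhang. A $p$-adic Waldspurger formula. {\em Duke Math. J.}, 167, 2018.

\bibitem{Mori} A.~Mori. Power series expansions of modular forms and their interpolation properties. {\em Int. J. Number Theory}, 7, 2011.

\bibitem{Pan} L.~Pan. The Fontaine-Mazur conjecture in the residually reducible case. {\em J. Amer. Math. Soc.}, 35, 2022.

\bibitem{PT} V.~Pa\v{s}k\=unas and S.-N.~Tung. Finiteness properties of the category of mod $p$ representations of $\mathrm{GL}_2(\Q_p)$. {\em Forum Math. Sigma}, 9, 2021.

\bibitem{RZ} M.~Rapoport and T.~Zink. {\em Period spaces for $p$-divisible groups}. Annals of Math. Studies 141, 1996.

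\bibitem{Rubin} K.~Rubin. Local units, elliptic units, Heegner points and elliptic curves. {\em Invent. Math.}, 88, 1987.

\bibitem{HSaito} H.~Saito. On Tunnell's formula for characters of $\mathrm{GL}(2)$. {\em Compositio Math.}, 85, 1993.

\bibitem{TSaito} T.~Saito. Modular forms and $p$-adic Hodge theory. {\em Invent. Math.}, 129, 1997.

\bibitem{Strauch} M.~Strauch. Geometrically connected components of Lubin-Tate deformation spaces with level structures. {\em Pure Appl. Math. Q.}, 4, 2008.

\bibitem{Tunnell} J.~Tunnell. Local $\epsilon$-factors and characters of $\mathrm{GL}(2)$. {\em Amer. J. Math.}, 105, 1983.

\bibitem{Wald} J.-L.~Waldspurger. Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie. {\em Compositio Math.}, 54, 1985.

\bibitem{YZZ} X.~Yuan, S.~Zhang and W.~Zhang. {\em The Gross-Zagier formula on Shimura curves}. Annals of Math. Studies 184, 2013.

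\end{thebibliography}
\end{document}
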